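\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\bR}{\mathbf{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\eps}{\epsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\av}[1]{\langle#1\rangle}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[The phase transition spectrum of surfaces]
{The phase transition spectrum of surfaces \\
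via a Zygmund inequality \\
for the sine-Gordon equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Weyl law for the min-max spectrum of the Allen--Cahn functional
that holds uniformly in $\eps$. On any closed surface of area $A$, and for the
sine-Gordon potential, the $p$-th width is asymptotic to
$8\sqrt{\pi A p} - 8\pi\eps p$ in the whole range $4\pi\eps^2 p \leq A$.
The two ends of this range correspond to the Weyl laws for the volume spectrum and
for the Laplacian. The main step is a sharp inequality for doubly periodic
solutions of the elliptic sine-Gordon equation, a nonlinear form of Zygmund's $L^4$
bound for eigenfunctions. On flat tori it yields a monotone quantity which runs
from the $p$-th Almgren--Pitts width to the $p$-th Laplace eigenvalue.
We also show that a universal limit profile exists in every dimension and for
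every even double-well potential.
\end{abstract}

\maketitle

\section{Introduction}

A closed surface $(M,g)$ of area $A$ carries two spectra whose growth is known
exactly. The eigenvalues $0 = \lambda_0 < \lambda_1 \leq \cdots$ of the Laplacian
obey Weyl's law. The Almgren--Pitts widths $\omega(p)$ obey the law of
Liokumovich--Marques--Neves~\cite{LMN}, whose constant was found by
Chodosh--Mantoulidis~\cite{CM}. As $p \to \infty$,
\begin{equation}\label{eq_weyl}
\lambda_p \sim 4\pi p / A
\quad\text{and}\quad
\omega(p) \sim \sqrt{\pi A p}.
\end{equation}
The purpose of this paper is to exhibit these as the two ends of a single explicit
law, which governs the min-max spectrum of the Allen--Cahn equation.

Given $\eps > 0$ and an even double-well potential $W$, the Allen--Cahn
energy of a function $u$ is
$E_\eps(u) = \int_M \frac{\eps}{2}\abs{\nabla u}^2 + \eps^{-1}W(u)$.
Gaspar--Guaraco~\cite{GG1} attached to it a sequence of min-max values, the widths
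\[
0 < c_\eps(1) \leq c_\eps(2) \leq \cdots \leq E_\eps(0),
\]
which make up the \emph{phase transition spectrum}. As in~\cite{CM} we use the
sine-Gordon potential, $W(t) = 1 + \cos t$ for $\abs{t} \leq \pi$.
Then $E_\eps(0) = 2A/\eps$, and the critical points solve
\begin{equation}\label{eq_sg}
\eps^2 \Delta u + \sin u = 0, \qquad \abs{u} \leq \pi.
\end{equation}

We briefly recall what is known about this spectrum. On round spheres the
lowest widths are attained by the ground states of
Caju--Gaspar--Guaraco--Matthiesen~\cite{CGGM}. Hiesmayr~\cite{Hiesmayr}, whose
paper was our starting point, identified the next width $c_\eps(5)$ of $\bS^3$
when $\eps$ is small; see Chen~\cite{Chen} for higher dimensions.
For each fixed $p$, the work of Gaspar--Guaraco~\cite{GG1} and Dey~\cite{Dey}
shows that $c_\eps(p)$ converges to a multiple of $\omega(p)$ as $\eps \to 0$.
These limits have been computed for the round $\bS^2$ in~\cite{CM} and for flat
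tori by Sun~\cite{Sun}. The result closest to ours is the Weyl law of
Gaspar--Guaraco~\cite{GG2}, in which one lets $\eps \to 0$ first and
$p \to \infty$ afterwards.

For a given small $\eps$, however, about $A/(4\pi\eps^2)$ of the widths lie
strictly below $E_\eps(0)$, and most of these have energy of order $\eps^{-1}$.
The comparison with minimal hypersurfaces, which needs bounded energy,
says nothing about them. Our main theorem covers the entire range.

\begin{thm}\label{thm_main}
Let $(M,g)$ be a closed surface of area $A$. As $p \to \infty$,
\[
c_\eps(p) = (1 + o(1)) \cdot
\begin{cases}
8\sqrt{\pi A p} - 8\pi\eps p & \text{if } 4\pi\eps^2 p \leq A,\\
2A/\eps & \text{if } 4\pi\eps^2 p \geq A,
\end{cases}
\]
where the term $o(1)$ tends to zero uniformly in $\eps \in (0,\infty)$.
\end{thm}

The proof is completed in Section~\ref{sec_widths}. Expressed through the counting
function, the theorem reads as follows.

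\begin{cor}\label{cor_counting}
For every $0 < \tau < 1$, as $\eps \to 0$,
\[
\#\{ p \mid c_\eps(p) \leq \tau E_\eps(0) \}
\sim \frac{A}{4\pi\eps^2}\big(1 - \sqrt{1-\tau}\big)^2 .
\]
\end{cor}

Behind Theorem~\ref{thm_main} stands a monotonicity formula on flat tori, which
holds for each individual $p$ and has no error term.

\begin{thm}\label{thm_monotone}
Let $M$ be a flat two-torus of area $A$, and $p \geq 1$. For
$0 < \eps \leq \lambda_p^{-1/2}$ define $\rho_p(\eps) \in [0,\eps^{-1}]$ by
\[
c_\eps(p) = A\big(4\rho_p(\eps) - 2\eps\rho_p(\eps)^2\big).
\]
Then $\rho_p$ is continuous and strictly increasing, with
\[
\lim_{\eps \to 0}\rho_p(\eps) = 2\omega(p)/A
\quad\text{and}\quad
\rho_p(\lambda_p^{-1/2}) = \lambda_p^{1/2}.
\]
In particular, for these $\eps$,
\[
8\omega(p) - 8\eps\,\omega(p)^2/A \leq c_\eps(p)
\leq A\big(4\lambda_p^{1/2} - 2\eps\lambda_p\big).
\]
\end{thm}

By~\eqref{eq_weyl} the two end values of $\rho_p$ are asymptotically equal,
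and this determines the widths at all intermediate $\eps$.

The integrability of the sine-Gordon equation entered min-max theory in~\cite{CM},
through the classification of finite index solutions in the plane by
Liu--Wei~\cite{LiuWei}. That classification describes an isolated crossing of
transition layers. Here the layers may fill the surface, and what we need is an
inequality valid for \emph{all} solutions on \emph{all} flat tori.
We write $\av{\cdot}$ for the mean value over the torus.

\begin{thm}\label{thm_zygmund}
Every solution of~\eqref{eq_sg} on a flat two-torus satisfies
\begin{equation}\label{eq_zygmund}
\eps^2\av{\abs{\nabla u}^2} + \av{\cos u}^2 \geq 1,
\end{equation}
with equality only if $u$ is constant.
\end{thm}

To explain the title, note that $\eps^2\av{\abs{\nabla u}^2} = \av{u\sin u}$.
For small $u$ the left-hand side of~\eqref{eq_zygmund} is therefore
$1 + \frac{1}{12}(3\av{u^2}^2 - \av{u^4})$ up to terms of order six.
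Thus~\eqref{eq_zygmund} is a nonlinear counterpart of the bound
$\av{\varphi^4} \leq 3\av{\varphi^2}^2$ for real Laplace eigenfunctions $\varphi$
on flat two-tori, which is the sharp form of an estimate of Zygmund~\cite{Zygmund}.
The inequality cannot be improved for any value of $\av{\cos u}$, because
min-max solutions saturate it in the limit.

\begin{cor}\label{cor_sharp}
Let $M$ be a flat two-torus of area $A$, and $0 < R < 1$. There are $\eps_p > 0$
with $4\pi\eps_p^2 p/A \to R^2$ and solutions $u_p$ of~\eqref{eq_sg} with
$\eps = \eps_p$ and $E_{\eps_p}(u_p) = c_{\eps_p}(p)$, so that as $p \to \infty$,
\[
\av{\cos u_p} \to 2R - 1
\quad\text{and}\quad
\eps_p^2\av{\abs{\nabla u_p}^2} \to 4R(1-R).
\]
\end{cor}

The existence of a limit profile, as opposed to its value, needs neither
integrability nor dimension two. We prove the following in
Appendix~\ref{app_higher}.

\begin{thm}\label{thm_higher}
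Let $d \geq 2$ and let $W$ be any even double-well potential. There is a
non-decreasing function $g_{d,W}$ on $(0,\infty)$ so that on every closed
$d$-manifold of volume $V$,
\[
\eps\, c_\eps(p)/V \to g_{d,W}(s)
\quad\text{whenever $\eps \to 0$ and $\eps^d p/V \to s \in (0,\infty)$.}
\]
\end{thm}

Theorem~\ref{thm_main} says that $g_{2,W}(s) = 2 - 2(1 - \sqrt{4\pi s})_+^2$ for
the sine-Gordon potential. We do not determine the profile for the quartic
potential, nor in dimension three or larger.

\section{Preliminary results}

We continue $W$ outside $[-\pi,\pi]$ by $W(t) = \frac12(\abs{t} - \pi)^2$, so that
$W \in C^2(\bR)$ and $W''$ is bounded. The widths do not depend on this choice,
as truncating a function at $\pm\pi$ does not increase its energy.
By the maximum principle, the critical points of $E_\eps$ are the smooth
solutions of~\eqref{eq_sg}. Apart from the constants $\pm\pi$, they have
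$\abs{u} < \pi$ everywhere.

\subsection{The min-max spectrum}

For a compact symmetric set $K \subset H^1(M)\setminus\{0\}$ let $\Ind K$ be its
$\bZ_2$-cohomological index~\cite{FR}, normalised so that the unit sphere of a
$q$-dimensional subspace has index $q$. The index is subadditive under unions,
and does not decrease under odd continuous maps that avoid zero.
Let $\calF_p$ be the family of such sets with $\Ind K \geq p+1$.
The widths are defined in~\cite{GG1} by
\[
c_\eps(p) = c_\eps(p;M) = \inf_{K \in \calF_p}\,\sup_{u \in K} E_\eps(u).
\]
Our potential has $\int_{-\pi}^{\pi}\sqrt{2W} = 8$, so the convergence theorem
of~\cite{GG1,Dey} takes the form
\begin{equation}\label{eq_dey}
\lim_{\eps \to 0} c_\eps(p) = 8\,\omega(p) \quad\text{for every } p \geq 1;
\end{equation}
see~\cite[\S 2]{CM} for the case of surfaces. We use nothing about
the numbers $\omega(p)$ beyond their positivity,
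\eqref{eq_weyl} and~\eqref{eq_dey}.
The Laplace spectrum enters through the following standard fact.

\begin{lem}\label{lem_threshold}
One has $c_\eps(p) \leq E_\eps(0)$, with equality if and only if
$\eps^2\lambda_p \geq 1$.
\end{lem}

\begin{proof}
Small spheres in the span of the first $p+1$ eigenfunctions belong to $\calF_p$.
They give $c_\eps(p) \leq E_\eps(0)$, and since $W(t) = 2 - t^2/2 + O(t^4)$ the
inequality is strict when $\eps^2\lambda_p < 1$.
Conversely every $K \in \calF_p$ contains some $u$ orthogonal to the first $p$
eigenfunctions, as otherwise there would be an odd map $K \to \bS^{p-1}$.
If $\eps^2\lambda_p \geq 1$ then $W(t) \geq 2 - t^2/2$ gives
$E_\eps(u) \geq E_\eps(0)$.
\end{proof}

\subsection{Dependence on the parameter}\label{subsec_parameter}

Fix $p$, put $t = \eps^2$, and write
\[
D(u) = \tfrac12\av{\abs{\nabla u}^2}, \qquad
F_t(u) = tD(u) + \av{W(u)} = \eps E_\eps(u)/A, \qquad
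f(t) = \eps c_\eps(p)/A.
\]
The function $f$ takes values in $[0,2]$. It is non-decreasing and $f(t)/t$ is
non-increasing, so $f$ is locally Lipschitz. The next lemma is a version of the
monotonicity trick of Struwe~\cite{Struwe}.

\begin{lem}\label{lem_derivative}
If $f$ is differentiable at $t$, then $F_t$ has a critical point $u$ with
$F_t(u) = f(t)$ and $D(u) \leq f'(t)$.
\end{lem}

\begin{proof}
For $t/2 < s < t$ pick $K_s \in \calF_p$ on which $F_t \leq f(t) + (t-s)^2$.
The $H^1$-gradient of $F_s$ is odd and globally Lipschitz, so its negative flow
$(\Theta^s_\tau)_{\tau \geq 0}$ consists of odd homeomorphisms of $H^1(M)$.
Hence $\Theta^s_1(K_s) \in \calF_p$, and some $u_s \in K_s$ satisfies
\[
f(s) \leq F_s(\Theta^s_1 u_s) \leq F_s(u_s) \leq F_t(u_s) \leq f(t) + (t-s)^2.
\]
As $F_t - F_s = (t-s)D$, this gives $\limsup_{s \to t} D(u_s) \leq f'(t)$.
It also gives
$\int_0^1 \lVert\nabla F_s(\Theta^s_\tau u_s)\rVert^2\,d\tau \to 0$ as $s \to t$.
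There are thus points $v_s$ on these flow lines with
\[
\lVert v_s - u_s\rVert_{H^1} \to 0, \qquad
\nabla F_s(v_s) \to 0, \qquad F_s(v_s) \to f(t).
\]
They are bounded in $H^1(M)$, and so form a Palais--Smale sequence for $F_t$.
Because $W'$ is Lipschitz and $H^1(M)$ embeds compactly in $L^2(M)$, a subsequence
converges strongly. Its limit is the required critical point.
\end{proof}

\section{A Zygmund-type inequality for the sine-Gordon equation}

This section contains the proof of Theorem~\ref{thm_zygmund}. The constants
$\pm\pi$ satisfy~\eqref{eq_zygmund} with equality, and by scaling we may take
$\eps = 1$. Let then $T = \bC/\Lambda$ be a flat torus with coordinate
$z = x + iy$, and let $u$ solve
\[
\Delta u = -\sin u, \qquad \abs{u} < \pi \quad\text{on } T.
\]
Write $a = u/2$. Let $\bD$ be the open unit disc and $\bH$ the open upper
half-plane, whose closure $\overline{\bH}$ is taken in the Riemann sphere.
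We will construct from $u$ a holomorphic function $X$ on $\bD$,
see~\eqref{eq_XY}, and identify the deficit in~\eqref{eq_zygmund}.

\begin{prop}\label{prop_identity}
The function $X$ satisfies
\[
\av{\abs{\nabla u}^2} + \av{\cos u}^2 = 1 + \frac{4}{\pi}\int_{\bD}\abs{X'}^2,
\]
and it is constant only if $u$ is.
\end{prop}

The proof follows after three lemmas. Its tools come from integrable systems and
Floquet theory. We use a family of flat connections, as
Pinkall--Sterling~\cite{PS} and Hitchin~\cite{Hitchin} did for tori, and an
analogue of the Weyl function and rotation number of Johnson--Moser~\cite{JM}.
For Hill's operator, identities involving the Dirichlet integral of the
quasimomentum appear in the work of Kargaev--Korotyaev~\cite{KK}.
We prove all that we need.

For $\zeta \in \bC\setminus\{0\}$ consider the one-forms
\begin{align*}
\alpha &= \tfrac14(u_x\,dy - u_y\,dx)
= \tfrac{i}{2}(a_{\bar z}\,d\bar z - a_z\,dz),\\
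\beta &= \tfrac14(\zeta^{-1}e^{ia}\,dz + \zeta e^{-ia}\,d\bar z),\\
\gamma &= \tfrac14(\zeta^{-1}e^{-ia}\,dz + \zeta e^{ia}\,d\bar z).
\end{align*}
When $\abs{\zeta} = 1$ all three are real, and $\beta,\gamma$ vanish nowhere.
Differentiating, and using the equation for $u$ in the last identity, we find
\begin{equation}\label{eq_flat}
d\beta = 2\alpha\wedge\beta, \qquad
d\gamma = -2\alpha\wedge\gamma, \qquad
d\alpha = \gamma\wedge\beta = -\tfrac14\sin u\,dx\wedge dy.
\end{equation}
These are the integrability conditions of the linear system
\begin{equation}\label{eq_lax}
d\Psi_1 = \alpha\Psi_1 + \beta\Psi_2, \qquad
d\Psi_2 = -\gamma\Psi_1 - \alpha\Psi_2.
\end{equation}
Let $\Phi(z) = \Phi(z,\zeta) \in SL(2,\bC)$ be its fundamental solution on $\bC$
with $\Phi(0) = I$. It is holomorphic in $\zeta$, and real when $\abs{\zeta} = 1$.
Periodicity of the coefficients gives $\Phi(z+v) = \Phi(z)\Phi(v)$ for
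$v \in \Lambda$. In particular the matrices $\Phi(v)$, $v \in \Lambda$, commute.
The ratio $m = \Psi_1/\Psi_2$ solves the Riccati equation
\begin{equation}\label{eq_riccati}
dm = \beta + 2\alpha m + \gamma m^2.
\end{equation}
The solutions of~\eqref{eq_riccati} with values in the Riemann sphere are
the maps $m(z) = \Phi(z)\cdot m(0)$, where matrices act as M\"obius transformations.

\begin{lem}\label{lem_weyl}
For $0 < \abs{\zeta} < 1$ there is exactly one $\Lambda$-periodic solution
$m(\cdot,\zeta)$ of~\eqref{eq_riccati} with values in $\bH$. Write it as
$m = ie^{i\psi}$ with $\abs{\re\psi} < \pi/2$. Then $\psi$ extends to a smooth
function on $T \times \bD$, holomorphic in $\zeta$, and $\psi(\cdot,0) = a$.
\end{lem}

\begin{proof}
Let $\zeta = re^{i\theta}$. On a vector $v = \abs{v}e^{i(\theta+\tau)}$ we have
\[
\im\beta(v) = \tfrac14\abs{v}(r^{-1} - r)\sin(\tau + a), \qquad
\im\gamma(v) = \tfrac14\abs{v}(r^{-1} - r)\sin(\tau - a).
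\]
The directions of lattice vectors are dense, so we can choose $v \in \Lambda$ with
$\abs{\tau - \pi/2} < \pi/2 - \max\abs{a}$. Both expressions are then positive
on all of $T$, and remain so for nearby $\zeta$.

Restrict~\eqref{eq_riccati} to the segment from $z$ to $z+v$. As $\alpha$ is
real, the resulting vector field points strictly into $\bH$ at every real $m$.
The same is true at $m = \infty$, because $n = -1/m$ solves
$dn = \gamma - 2\alpha n + \beta n^2$. Therefore the M\"obius transformation
\[
M(z) = \Phi(z+v)\Phi(z)^{-1} = \Phi(z)\Phi(v)\Phi(z)^{-1}
\]
maps $\overline{\bH}$ into $\bH$. By Brouwer's theorem and the Schwarz lemma it has
exactly one fixed point $m(z)$ in $\bH$, and this is its attracting fixed point.
Conjugation preserves attracting fixed points, so $m(z) = \Phi(z)\cdot m(0)$ and
$m$ solves~\eqref{eq_riccati}. It is periodic because $M$ is. Any periodic solution
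with values in $\bH$ is fixed by $M(z)$ at each $z$, which proves uniqueness.
In particular $m$ does not depend on the choice of $v$. It is holomorphic in
$\zeta$ by the implicit function theorem.

The real part of $\psi(z,\cdot)$ is bounded, so the singularity at $\zeta = 0$ is
removable. Cauchy's formula on $\abs{\zeta} = 1/2$ shows that the extension is
smooth in $(z,\zeta)$. In terms of $\psi$, equation~\eqref{eq_riccati} reads
\begin{equation}\label{eq_psi}
d\psi = -2i\alpha + \gamma e^{i\psi} - \beta e^{-i\psi}.
\end{equation}
Its $dz$-component is $2\zeta(\psi + a)_z = i\sin(\psi - a)$. At $\zeta = 0$ we get
$\sin(\psi - a) = 0$, and since $\abs{\re(\psi - a)} < \pi$ this means $\psi = a$.
\end{proof}

Define two holomorphic functions on $\bD$ by
\begin{equation}\label{eq_XY}
X(\zeta) = \av{\cos\psi\cos a}, \qquad Y(\zeta) = \av{\sin\psi\sin a}.
\end{equation}
Their values at the origin are
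\begin{equation}\label{eq_origin}
X(0) = \tfrac12(1 + \av{\cos u}) > 0, \qquad Y(0) = \tfrac12(1 - \av{\cos u}).
\end{equation}
For $0 < \abs{\zeta} < 1$ let $\Psi$ be a solution of~\eqref{eq_lax} with
$\Psi_1/\Psi_2 = m$. Neither component vanishes, and
$d\log(\Psi_1\Psi_2) = \beta/m - \gamma m = -i\eta$, where
\[
\eta = \tfrac12\big(\zeta^{-1}\cos(\psi - a)\,dz + \zeta\cos(\psi + a)\,d\bar z\big).
\]
So $\eta$ is a closed form on $T$. Write its mean as
$\av{\eta} = k_1\,dx + k_2\,dy$, and $k = k(\zeta) = (k_1,k_2) \in \bC^2$.
For a vector $v \in \bR^2 = \bC$,
\begin{equation}\label{eq_k}
k\cdot v = \tfrac12\big(\zeta^{-1}(X+Y)\,v + \zeta(X-Y)\,\bar v\big).
\end{equation}
We write $k = P + iQ$ with $P,Q \in \bR^2$, and identify vectors with constant
one-forms.

\begin{lem}\label{lem_bands}
There is a finite set $S \subset \partial\bD$ with the following properties.
The functions $X,Y$ extend continuously to $\overline{\bD}$ and holomorphically
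across $\partial\bD\setminus S$. Near $\zeta_0 \in S$ their derivatives are
$O(\abs{\zeta - \zeta_0}^{-1/2})$.
The map $m$ extends across $\partial\bD\setminus S$ as a smooth map into the
Riemann sphere. Each component of $\partial\bD\setminus S$ is
\begin{itemize}
\item either a \emph{band}, on which $Q = 0$ and $m$ takes values in $\bH$,
\item or a \emph{gap}, on which $P$ is constant and $m$ takes values in
$\bR\cup\{\infty\}$.
\end{itemize}
\end{lem}

\begin{proof}
Let $v_1,v_2$ be a basis of $\Lambda$. As $m$ is periodic, $\Psi(0)$ is an
eigenvector of $\Phi(v_j)$, with eigenvalue $\mu_j$ say. The period of $\eta$
along $v_j$ is $k\cdot v_j$, so $\mu_j^2 = e^{-ik\cdot v_j}$ and
\begin{equation}\label{eq_discriminant}
\cos(k\cdot v_j) = H_j(\zeta), \quad\text{where }
H_j = \tfrac12\big(\tr\Phi(v_j)\big)^2 - 1.
\end{equation}
The function $H_j$ is holomorphic on $\bC\setminus\{0\}$. It is not constant,
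because $k\cdot v_j$ has a pole at the origin by~\eqref{eq_origin}
and~\eqref{eq_k}. Hence the set $S$ of points of $\partial\bD$ where $H_1^2 = 1$ or
$H_2^2 = 1$ is finite. Near $\zeta_0 \in \partial\bD$ each branch of $\arccos H_j$
is a holomorphic function of $\zeta$ if $\zeta_0 \notin S$, and of
$(\zeta - \zeta_0)^{1/2}$ if $\zeta_0 \in S$. The assertions about $X$ and $Y$
follow on solving~\eqref{eq_k} for them.

Near $\zeta_0 \in \partial\bD\setminus S$ the matrix $\Phi(v_1)$ has distinct
eigenvalues, so its two eigenlines depend holomorphically on $\zeta$. Inside $\bD$
one of them is $m(0,\zeta)$. This extends $m(0,\cdot)$, and with it
$m(z,\cdot) = \Phi(z)\cdot m(0,\cdot)$. At $\zeta_0$ we obtain a periodic solution
of~\eqref{eq_riccati} with values in $\overline{\bH}$.

At $\zeta_0$ the matrices $\Phi(v_1),\Phi(v_2) \in SL(2,\bR)$ commute and each has
distinct eigenvalues, so they have the same eigenlines. If these are not real,
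then both matrices are elliptic. In this case $m$ takes values in $\bH$, and
$-1 < H_j < 1$, so that $k$ is real by~\eqref{eq_discriminant}. Otherwise both
matrices are hyperbolic. Then $m$ takes values in $\bR\cup\{\infty\}$, and
$H_j > 1$, so that $P\cdot v_j \in 2\pi\bZ$. By continuity the same alternative
holds along each component of $\partial\bD\setminus S$, and in the second case $P$
is constant there.
\end{proof}

To bring in the Dirichlet energy of $u$, consider
\[
J(\zeta) = \av{\re\psi\,\sin u}.
\]
This is a bounded harmonic function on $\bD$, and
$J(0) = \frac12\av{u\sin u} = \frac12\av{\abs{\nabla u}^2}$.

\begin{lem}\label{lem_boundary}
At every $\zeta_0 \in \partial\bD\setminus S$ the function $J$ has the limit
$2\det(P(\zeta_0),Q(\zeta_0))$.
\end{lem}

\begin{proof}
Suppose first that $\zeta_0$ lies in a band. Then $\psi$ extends smoothly to
$\zeta_0$, where we write $\psi = \sigma + i\nu$ with $\abs{\sigma} < \pi/2$.
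As $Q = 0$, we must show that $\av{\sigma\sin u} = 0$.
The real and imaginary parts of~\eqref{eq_psi} are
\[
d\sigma = \cos\sigma\,(\gamma e^{-\nu} - \beta e^{\nu}), \qquad
d\nu = -2\alpha + \sin\sigma\,(\gamma e^{-\nu} + \beta e^{\nu}).
\]
With~\eqref{eq_flat} they give
$d\sigma\wedge d\nu = -2\,d\sigma\wedge\alpha + 2\sin\sigma\cos\sigma\,d\alpha$.
Multiply by $h'(\sigma)$, for a smooth function $h$, and integrate over $T$.
The left-hand side is exact, and after an integration by parts we get
\[
\int_T \big(h(\sigma) + h'(\sigma)\sin\sigma\cos\sigma\big)\,d\alpha = 0.
\]
The function $h(\sigma) = \sigma + \cot\sigma\,\log\cos\sigma$ is smooth on
$(-\pi/2,\pi/2)$, and for this choice the bracket equals $\sigma$.
By~\eqref{eq_flat}, $\av{\sigma\sin u} = 0$.

Now suppose that $\zeta_0$ lies in a gap. At $\zeta_0$ we can take $\Psi$ real, say
$(\Psi_1,\Psi_2) = e^{\ell}(\sin\chi,\cos\chi)$ with $m = \tan\chi$.
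Then $\chi$ descends to a smooth map $T \to \bR/\pi\bZ$, and $d\ell$ to a closed
form on $T$. From~\eqref{eq_lax},
\begin{equation}\label{eq_prufer}
\begin{aligned}
d\chi &= \beta\cos^2\chi + \alpha\sin2\chi + \gamma\sin^2\chi,\\
d\ell &= -\alpha\cos2\chi + \tfrac12(\beta - \gamma)\sin2\chi.
\end{aligned}
\end{equation}
We claim that
\begin{equation}\label{eq_means}
\av{d\chi} = P/2 \quad\text{and}\quad \av{d\ell} = Q/2.
\end{equation}
Indeed, for $0 < \abs{\zeta} < 1$ we have
$(\Psi_2 - i\Psi_1)^2 = \Psi_1\Psi_2\,(1 - im)^2/m$.
Both $m$ and $1 - im$ take values in a half-plane, and so have periodic logarithms.
Hence the form
\[
d\log(\Psi_2 - i\Psi_1) = -\frac{\gamma m + \alpha + i(\alpha m + \beta)}{1 - im}
\]
has mean $-ik/2$. The right-hand side is continuous in $m \in \overline{\bH}$, so
this remains true at $\zeta_0$. There the form equals $d\ell - i\,d\chi$,
and~\eqref{eq_means} follows.

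Let $\Gamma_0 = \{\chi = 0\}$ and $\Gamma_1 = \{\chi = \pi/2\}$ in $T$.
On these sets $d\chi$ equals $\beta$ and $\gamma$ respectively, so they are regular
level sets, possibly empty. Orient the regular level sets of $\chi$ as boundaries
of the side where $\chi$ is smaller. They are all homologous and $d\ell$ is closed,
so the coarea formula gives
\[
\int_T d\chi\wedge d\ell = \pi\int_{\Gamma_0}d\ell = \pi\int_{\Gamma_1}d\ell.
\]
The region $\Omega = \{0 < m < \infty\}$ has oriented boundary
$\Gamma_1 - \Gamma_0$. By~\eqref{eq_prufer}, $d\ell = \alpha$ on $\Gamma_1$ and
$d\ell = -\alpha$ on $\Gamma_0$. Therefore
\[
\int_\Omega d\alpha = \int_{\Gamma_1}d\ell + \int_{\Gamma_0}d\ell
= \frac{2}{\pi}\int_T d\chi\wedge d\ell = \frac{\area(T)}{2\pi}\det(P,Q).
\]
In the last step we replaced the two closed forms by their means~\eqref{eq_means},
from which they differ by exact forms.

Finally, as $\zeta \to \zeta_0$ the function $\re\psi = \arg m - \pi/2$ tends to
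$-\pi/2$ on $\Omega$ and to $\pi/2$ almost everywhere else. By dominated
convergence, $\av{\sin u} = 0$ and~\eqref{eq_flat},
\[
J(\zeta) \to -\frac{\pi}{\area(T)}\int_\Omega\sin u
= \frac{4\pi}{\area(T)}\int_\Omega d\alpha = 2\det(P,Q). \qedhere
\]
\end{proof}

We can now prove Proposition~\ref{prop_identity}, and with it
Theorem~\ref{thm_zygmund}.

\begin{proof}
For $\zeta = e^{i\theta}$ let $e = (\cos\theta,\sin\theta)$ and
$e^\perp = (-\sin\theta,\cos\theta)$. Then~\eqref{eq_k} says that
$k = Xe + iYe^\perp$, that is
\[
P = (\re X)\,e - (\im Y)\,e^\perp, \qquad Q = (\im X)\,e + (\re Y)\,e^\perp.
\]
It follows that
\[
\det(P,Q) = \re(XY) + 2\im X\im Y.
\]
On a band $\im X = 0$. On a gap
$0 = e\cdot\partial_\theta P = \partial_\theta\re X + \im Y$.
So on all of $\partial\bD\setminus S$,
\[
\im X\im Y = -\im X\;\partial_\theta\re X.
\]
Apply Green's formula on $\bD$ with small discs around the points of $S$ removed.
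The bound on $X'$ from Lemma~\ref{lem_bands} lets us shrink these discs to points,
and we obtain
\[
\int_0^{2\pi}\im X\im Y\,d\theta = -\int_{\partial\bD}\im X\;d(\re X)
= \int_{\bD}\abs{X'}^2.
\]
Lemma~\ref{lem_boundary} and the mean value property of the bounded harmonic
functions $J$ and $\re(XY)$ now give
\[
\av{\abs{\nabla u}^2} = 2J(0) = \frac{2}{\pi}\int_0^{2\pi}\det(P,Q)\,d\theta
= 4X(0)Y(0) + \frac{4}{\pi}\int_{\bD}\abs{X'}^2.
\]
By~\eqref{eq_origin}, $4X(0)Y(0) = 1 - \av{\cos u}^2$, which proves the identity.

If $X$ is constant, then $P\cdot e = X(0) > 0$ on $\partial\bD$. This cannot hold
on an arc where $P$ is constant, so there are no gaps. Then $Q = 0$ on
$\partial\bD$, and the last display gives $\nabla u = 0$.
\end{proof}

\section{Asymptotics of the widths}\label{sec_widths}

\subsection{Monotonicity on flat tori}

Let $M$ be a flat torus. We use the notation of
Section~\ref{subsec_parameter}, and begin with Theorem~\ref{thm_monotone}.

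\begin{proof}
Define $r = r(t) \in [0,1]$ by $f = 4r - 2r^2$, so that
$\rho_p(\eps) = r(t)/\sqrt{t}$. The function $r$ is continuous.
By Lemma~\ref{lem_threshold}, $r(1/\lambda_p) = 1$, while on $(0,1/\lambda_p)$ we
have $r < 1$ and $r$ is locally Lipschitz.

Let $t < 1/\lambda_p$ be a point where $f$ is differentiable, and let $u$ be the
critical point given by Lemma~\ref{lem_derivative}. Put
$w = \frac12\av{W(u)} \in [0,1]$. Theorem~\ref{thm_zygmund} says that
$tD(u) \geq 2w(1-w)$. Therefore
\[
4r - 2r^2 = tD(u) + 2w \geq 4w - 2w^2,
\]
which forces $w \leq r$. Substituting this back,
\begin{equation}\label{eq_squeeze}
2r(1-r) \leq f - 2w = tD(u) \leq tf'(t) = 4(1-r)\,tr'(t).
\end{equation}
Thus $2tr' \geq r$ almost everywhere, and $\rho_p$ is non-decreasing.

The value of $\rho_p$ at $\lambda_p^{-1/2}$ is $\lambda_p^{1/2}$. As $\eps \to 0$
we have $r \to 0$ by~\eqref{eq_dey}, and so
$\rho_p(\eps) = c_\eps(p)/(A(4 - 2r)) \to 2\omega(p)/A$.
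This limit is positive. Hence $0 < f < 2$ on $(0,1/\lambda_p)$, and the critical
point $u$ above is none of the constants $0,\pm\pi$. The inequality of
Theorem~\ref{thm_zygmund} is then strict, so $2tr' > r$ almost everywhere and
$\rho_p$ is strictly increasing. The bounds for $c_\eps(p)$ follow because
$4\rho - 2\eps\rho^2$ is increasing in $\rho \in [0,\eps^{-1}]$.
\end{proof}

The same computation gives Corollary~\ref{cor_sharp}.

\begin{proof}
The total increase of $\log\rho_p$ is
$\delta_p = \log\big(A\lambda_p^{1/2}/(2\omega(p))\big) > 0$, and
$\delta_p \to 0$ by~\eqref{eq_weyl}. Let $\bar\eps_p = R\sqrt{A/(4\pi p)}$.
For large $p$ the interval $[\bar\eps_p,e^{\sqrt{\delta_p}}\bar\eps_p]$ lies in
$(0,\lambda_p^{-1/2})$, and it contains a point $\eps_p$ where $\rho_p$ is
differentiable with $\eps\rho_p'/\rho_p \leq 2\sqrt{\delta_p}$.
At $t = \eps_p^2$ we have $r \to R$ and
$2tr' = r(1 + \eps\rho_p'/\rho_p) \to R$.
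Let $u_p$ be given by Lemma~\ref{lem_derivative}. By~\eqref{eq_squeeze},
$tD(u_p) \to 2R(1-R)$, and so $\av{W(u_p)} = f - tD(u_p) \to 2R$.
\end{proof}

\subsection{Comparison between surfaces}

To pass from tori to other surfaces we cut one surface into pieces and place them
in another, as in~\cite{LMN,GG2}. What matters here is that the error is
independent of both $\eps$ and $p$.

\begin{lem}\label{lem_comparison}
Let $M,M'$ be closed surfaces with $\area(M) < \area(M')$, and let $\delta > 0$.
There is a constant $C$ so that for all $\eps > 0$ and $p \geq 1$,
\[
c_\eps(p;M) \leq (1+\delta)\,c_\eps(p;M') + C.
\]
\end{lem}

\begin{proof}
Choose $\kappa > 1$ with $\kappa^4 \leq 1+\delta$ and
$\kappa^2\area(M) < \area(M')$. Triangulate both surfaces smoothly, so finely that
each triangle lies in a chart where the metric is between $\kappa^{-1}$ and $\kappa$
times the Euclidean one. Draw a square grid of mesh $h$ in every chart.
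As $h \to 0$, the squares that meet their respective triangle in $M$ number at most
$(\kappa\area(M) + o(1))h^{-2}$ in total. The squares contained in their respective
triangle in $M'$ number at least $(\kappa^{-1}\area(M') - o(1))h^{-2}$.
Fix $h$ so small that the first collection injects into the second.

Let $U_1,\dots,U_N \subset M$ be the intersections of the open triangles with the
open squares of their grids. Translating squares in the charts gives embeddings
$\phi_j: U_j \to M'$ with disjoint images, which distort the metric by a factor of
at most $\kappa^2$. The set $\Gamma = M\setminus\bigcup_j U_j$ lies in finitely many
smooth arcs. Hence $b = \dist(\cdot,\Gamma)$ satisfies
$\area\{b < s\} \leq C_0 s$ for some $C_0$ and all $s > 0$.

Given $u \in H^1(M')$, let $\bar u$ be its truncation at $\pm\pi$, and set
\[
Lu = \max\{-b/\eps,\ \min\{b/\eps,\ \bar u\circ\phi_j\}\} \quad\text{on } U_j.
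\]
On $U_j$ this function is of class $H^1$ and bounded by $b/\eps$ in absolute value,
so it belongs to $H_0^1(U_j)$. Thus $L$ maps $H^1(M')$ to $H^1(M)$. It is odd, and it
is continuous because the lattice operations are continuous in $H^1$.
Where $b \geq \pi\eps$ we have $Lu = \bar u\circ\phi_j$. Elsewhere
$\abs{\nabla Lu}^2 \leq \abs{\nabla(\bar u\circ\phi_j)}^2 + \eps^{-2}$ and
$W(Lu) \leq 2$. Consequently
\[
E_\eps(Lu) \leq (1+\delta)E_\eps(u) + C, \quad\text{with } C = \tfrac52\pi C_0.
\]
Let $K \in \calF_p$ be a family on $M'$. If $0 \notin L(K)$ then
$L(K) \in \calF_p$. If $0 \in L(K)$ then Lemma~\ref{lem_threshold} applies.
In both cases $c_\eps(p;M) \leq \sup_{L(K)}E_\eps$, and the claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm_main}}

Let $G(R) = 1 - (1-R)_+^2$ for $R \geq 0$. The asymptotic value in the theorem is
\[
m_\eps(p,A) = \frac{2A}{\eps}\,G\big(\eps\sqrt{4\pi p/A}\big).
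\]
As $G$ is concave and non-decreasing with $G(0) = 0$,
\begin{equation}\label{eq_G}
G(R) \leq G(\kappa R) \leq \kappa G(R) \quad\text{for all } \kappa \geq 1.
\end{equation}

\begin{proof}
Suppose first that $M$ is a flat torus. Set $\rho_p(\eps) = \lambda_p^{1/2}$ for
$\eps > \lambda_p^{-1/2}$. By Lemma~\ref{lem_threshold} and
Theorem~\ref{thm_monotone}, for every $\eps > 0$,
\[
c_\eps(p) = \frac{2A}{\eps}\,G(\eps\rho_p(\eps))
\quad\text{and}\quad
\frac{2\omega(p)}{A} \leq \rho_p(\eps) \leq \lambda_p^{1/2}.
\]
By~\eqref{eq_weyl} both bounds for $\rho_p$ are asymptotic to $\sqrt{4\pi p/A}$.
With~\eqref{eq_G} this shows that $c_\eps(p)/m_\eps(p,A) \to 1$ uniformly in $\eps$.

Now let $M$ be arbitrary, and put $\eps_p = \sqrt{A/(4\pi p)}$. Given $\delta > 0$,
let $T_\pm$ be flat tori of area $(1+\delta)^{\pm1}A$. By~\eqref{eq_G}, replacing
$A$ with either of these areas changes $m_\eps(p,A)$ by a factor of at most
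$1+\delta$. Apply Lemma~\ref{lem_comparison} to the pairs $(M,T_+)$ and $(T_-,M)$.
Together with the case of tori this gives
\[
(1+\delta)^{-3}\,m_\eps(p,A) - C \leq c_\eps(p;M) \leq (1+\delta)^3\,m_\eps(p,A) + C
\]
for all large $p$ and all $\eps > 0$, where $C$ depends on neither.
When $\eps \leq \eps_p$ we have $m_\eps(p,A) \geq 4\sqrt{\pi Ap}$, so that $C$ is
negligible as $p \to \infty$. Since $\delta$ was arbitrary, the ratio
$c_\eps(p;M)/m_\eps(p,A)$ tends to one uniformly in $\eps \leq \eps_p$.

When $\eps \geq \eps_p$ this ratio equals $\eps c_\eps(p;M)/(2A)$, which is
non-decreasing in $\eps$ and at most one. It therefore lies between its value at
$\eps_p$ and one, and the theorem follows.
\end{proof}

To obtain Corollary~\ref{cor_counting}, take
$p = \lfloor R^2A/(4\pi\eps^2)\rfloor$ with $0 < R < 1$ fixed.
By Theorem~\ref{thm_main}, $c_\eps(p)/E_\eps(0) \to G(R)$ as $\eps \to 0$.
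The limit is smaller or larger than $\tau$ according as $R$ is smaller or larger
than $1 - \sqrt{1-\tau}$. The corollary follows because the widths are
non-decreasing in $p$.

\begin{rem}
The upper bound in Theorem~\ref{thm_main} uses only the monotonicity of $\rho_p$ and
Weyl's law for the Laplacian on flat tori. The results quoted about $\omega(p)$
are needed for the lower bound alone.
\end{rem}

\appendix

\section{Modifications in higher dimensions}\label{app_higher}

Here we prove Theorem~\ref{thm_higher}. We only use that $W$ is continuous, even
and non-negative, and vanishes at its two wells. The widths of a compact domain
with Lipschitz boundary are defined as before, with no boundary condition.
Small spheres in spaces of smooth functions again show that
$c_\eps(p) \leq E_\eps(0)$.

Lemma~\ref{lem_comparison} remains true in dimension $d$ for such potentials, and
$M'$ may be a Euclidean cube. In its proof one uses simplices and cubical grids,
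truncates at the wells of $W$, and replaces the bound $W \leq 2$ by the maximum of
$W$ between the wells. We also need the Lusternik--Schnirelmann inequality
of~\cite{LMN,GG2}, in the following form.

\begin{lem}\label{lem_ls}
If $\Omega_1,\dots,\Omega_N \subset M$ are Lipschitz domains with disjoint interiors,
then $c_\eps(Nq;M) \geq \sum_j c_\eps(q;\Omega_j)$ for all $q \geq 1$.
\end{lem}

\begin{proof}
Let $K \in \calF_{Nq}$ and $\delta > 0$. Let $K_j$ be the compact set of those
$u \in K$ whose energy in $\Omega_j$ is at most $c_\eps(q;\Omega_j) - \delta$.
No such $u$ vanishes identically on $\Omega_j$, so restriction to $\Omega_j$ shows
that $\Ind K_j \leq q$. By subadditivity the $K_j$ do not cover $K$. A function in
$K\setminus\bigcup_j K_j$ has energy at least
$\sum_j c_\eps(q;\Omega_j) - N\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_higher}]
Let $Q_l = [0,l]^d$. By scaling,
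\begin{equation}\label{eq_scaling}
\eps\,c_\eps(p;Q_l) = l^d\,(\eps/l)\,c_{\eps/l}(p;Q_1).
\end{equation}
Define
\[
h(s) = \limsup_{\eps \to 0}\,\eps\,c_\eps(\lfloor s\eps^{-d}\rfloor;Q_1),
\qquad g_{d,W}(s) = \sup_{0 < s' < s}h(s').
\]
Both functions are non-decreasing and at most $W(0)$.
Let $\eps \to 0$ and $\eps^d p/V \to s$.

For the upper bound take $\delta > 0$ and $l^d = (1+\delta)V$. Then
$(\eps/l)^d p \to s/(1+\delta) < s$. Lemma~\ref{lem_comparison} with $M' = Q_l$
and~\eqref{eq_scaling} give
\[
\limsup\,\eps\,c_\eps(p;M)/V \leq (1+\delta)^2\,g_{d,W}(s).
\]

For the lower bound take $s' < s$ and $0 < \delta < 1$ with $(1+\delta)s' < s$.
Choose $\eps_0$ so that $q = \lfloor s'\eps_0^{-d}\rfloor \geq 1$ and
$\eps_0 c_{\eps_0}(q;Q_1) \geq h(s') - \delta$, and put $l = \eps/\eps_0$.
Fix a fine triangulation of $M$, and use grids of mesh $l$ as in the proof of
Lemma~\ref{lem_comparison}. For small $\eps$ this produces $N$ copies of $Q_l$ in $M$
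with disjoint interiors, on which the energy differs from the Euclidean one by a
factor of at most $1+\delta$, and with $(1-\delta)V \leq Nl^d \leq (1+\delta)V$.
Then $Nq \leq (1+\delta)s'V\eps^{-d} \leq p$ for small $\eps$.
By Lemma~\ref{lem_ls} and~\eqref{eq_scaling},
\[
\liminf\,\eps\,c_\eps(p;M)/V \geq \frac{1-\delta}{1+\delta}\,\big(h(s') - \delta\big).
\]
Letting $\delta \to 0$ in both bounds and then $s' \to s$ completes the proof.
\end{proof}

\end{document}
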